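\documentclass[12pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Local and global homogeneity]{Local and global homogeneity of foliations of spheres}
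\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a singular Riemannian foliation of a round sphere, with closed leaves, whose leaf space has no boundary. We show that if the infimum of the curvature of the leaf space is $1$ and the local models of the foliation come from representations, then the foliation itself comes from a representation. We also prove, with no assumption on the local models, that a foliation with closed leaves is homogeneous whenever its singular strata have large enough codimension.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{singular Riemannian foliation} is a partition of a Riemannian manifold into connected submanifolds, called leaves, whose tangent spaces are spanned by smooth vector fields, and such that a geodesic normal to one leaf is normal to all the leaves it meets. Such foliations of the unit sphere $SV$ of a Euclidean space $V$ are the local models for all others. The basic examples are the orbit decompositions of connected subgroups of $\OO(V)$, which are called \emph{homogeneous}. Results about orbit spaces, such as the lifting of isometries \cite{Mendes} and the diameter gap \cite{GLLM}, use the group in an essential way, and it is a central problem to decide when a foliation comes from a group.

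Not all do. There are the octonionic Hopf fibration $S^{15}\to S^8$, the isoparametric foliations of \cite{FKM}, and the Clifford and composed foliations that generalize both \cite{Rad14,GR}. In the positive direction, Thorbergsson proved that irreducible isoparametric foliations of codimension at least two in the sphere are homogeneous \cite{Tho}. So are all foliations without singular leaves other than the octonionic Hopf fibration, by work of Gromoll, Grove, Wilking and Lytchak \cite{GG,Wil,LW}, and all foliations with leaves of dimension at most three, by work of Radeschi \cite{Rad12}. A typical representation belongs to none of these three classes.

Here we give a criterion for the typical case. Let $\F$ be a singular Riemannian foliation of $SV$ with closed leaves, extended to $V$ by homotheties. The normal space to the leaf through $x\in V$ carries a \emph{slice foliation} $\F_x$, which plays the role of the slice representation. Following Molino \cite{Mol94}, $\F$ is called \emph{orbit-like} if $\F_x$ is homogeneous for all $x\neq0$. If the leaf space $X=SV/\F$ has dimension at least two, let $\kappa_X\geq1$ be the infimum of the sectional curvatures of its regular part, as in \cite{GL}. Our main result says that homogeneity is a local property:

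\begin{maintheorem}\label{MT}
Let $\F$ be a singular Riemannian foliation of $SV$ with closed leaves, whose leaf space $X$ has no boundary and satisfies $\kappa_X=1$. Then $\F$ is homogeneous if and only if it is orbit-like.
\end{maintheorem}

Neither irreducibility nor a bound on the dimension of the leaves is assumed. Among representations, the two hypotheses on $X$ are the rule: see \cite{Gor} for the exceptions to $\kappa_X=1$, and \cite{GKW} for the representations of simple groups with boundary.

The proof complexifies $\F$ and studies its tangent sheaf on complex projective space. Jacobi fields trivialize this sheaf along a general horizontal projective plane, away from finitely many points. If the sheaf is locally free at these points, an argument of Horrocks extends the Jacobi fields to Killing fields. We show that each of these points is either accounted for by a real slice foliation, or forces the curvature of $X$ to be large.

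The method also locates the source of inhomogeneity when $\F$ is not orbit-like. Let $\ell$ be the maximal dimension of a leaf. A \emph{singular stratum} is a connected component $\Sigma\subset V$ of the union of the leaves of some dimension $\ell_\Sigma<\ell$; the one through the origin is included. Its \emph{transverse foliation} is the restriction of $\F_x$, for $x\in\Sigma$, to the unit sphere in the normal space of $\Sigma$.

\begin{maintheorem}\label{MT:structure}
Let $\F$ be an inhomogeneous singular Riemannian foliation of $SV$ with closed leaves, whose leaf space has no boundary. Then some singular stratum has a transverse foliation $\F'$ that is orbit-like and inhomogeneous. The leaf space $Y$ of any such $\F'$ has dimension at least two, and:
\begin{enumerate}[(a)]
\item $\kappa_Y>1$.
\item Let $\gamma$ be the projection to $Y$ of a horizontal unit speed geodesic through a regular point, and let $k(\theta)$ be the least curvature of a plane containing $\gamma'(\theta)$. Then $\frac1\pi\int_0^\pi k(\theta)\,d\theta\geq4$.
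\item Either $\F'$ is the octonionic Hopf fibration, or its regular leaves have dimension at least $\dim Y$.
\end{enumerate}
\end{maintheorem}

Part (c) gives a criterion whose hypothesis involves only dimensions:

\begin{maintheorem}\label{MT:codim}
Let $\F$ be a singular Riemannian foliation of $SV$ with closed leaves, such that every singular stratum $\Sigma\subset V$ satisfies
\[ \codim\Sigma\geq 2(\ell-\ell_\Sigma)+2. \]
Then $\F$ is homogeneous if and only if none of its transverse foliations is the octonionic Hopf fibration. In particular, $\F$ is homogeneous if all the inequalities are strict.
\end{maintheorem}

The octonionic Hopf fibration shows that the curvature hypothesis in Theorem \ref{MT} cannot be dropped, and that the constant $4$ in Theorem \ref{MT:structure} is sharp. We do not classify the foliations $\F'$ that occur in Theorem \ref{MT:structure}, and we do not treat leaf spaces with boundary; see Remarks \ref{R:exceptions} and \ref{R:boundary}.

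Section \ref{S:prelim} recalls what we need about slices and basic polynomials. Section \ref{S:complex} introduces the complexified foliation, and Section \ref{S:Killing} constructs Killing fields. Section \ref{S:curvature} turns the obstruction to this construction into a curvature bound and proves Theorem \ref{MT}. Theorems \ref{MT:structure} and \ref{MT:codim} are proved in Section \ref{S:consequences}.

\section{Slices and basic polynomials}\label{S:prelim}

From now on, a \emph{foliation} of $V$ is the cone over a singular Riemannian foliation of $SV$ with closed leaves. See \cite{Mol88,MR} for background. Put $n=\dim V$ and $m=n-\ell=\dim X+1$. Write $L_x$ for the leaf through $x$, and $H_x=(T_xL_x)^\perp$ for the horizontal space, which contains $x$. A point is \emph{regular} if its leaf has dimension $\ell$, and \emph{principal} if in addition the leaf has trivial holonomy.

If $z\in H_x$ is independent of $x$, then the plane $P$ spanned by $x$ and $z$ is the cone over a horizontal great circle, so $P\subset H_y$ for all $y\in P$. We call $P$ a \emph{horizontal plane}.

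Let $\cA$ be the algebra of \emph{basic} polynomials, those that are constant on leaves. It contains $r^2=\la x,x\ra$, and it contains $\la\nabla f,\nabla g\ra$ whenever it contains $f$ and $g$. We use the following results.

\begin{enumerate}
\item[(F1)] \cite{LR} The algebra $\cA$ has finitely many homogeneous generators $\rho_1,\dots,\rho_d$. The map $\rho=(\rho_1,\dots,\rho_d)$ induces a homeomorphism from $V/\F$ to the closed semi-algebraic set $\rho(V)\subset\R^d$. Averaging over leaves defines an $\cA$-linear, degree-preserving projection $\Av:\R[V]\to\cA$.
\item[(F2)] \cite[Theorem B]{MR} Every smooth basic function is a smooth function of $\rho$. In particular, $\rho$ embeds the principal part of $V/\F$ as an $m$-dimensional submanifold, and $d\rho$ has generic rank $m$.
\item[(F3)] \cite[Theorem A and Section 3.2]{MR} Near $a\in V$, the foliation $\F$ is diffeomorphic to the product of a piece of $L_a$ with $(H_a,\F_a)$. For each $y\in L_a$ there is a linear isometry $\phi:H_a\to H_y$ such that $y+\phi(v)\in L_{a+v}$ for all $v\in H_a$.
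\end{enumerate}

The point leaves of $\F_a$ form a subspace containing $a$, which splits off as a trivial factor. For singular $a$, the other factor is the cone over the transverse foliation. We say that $\F$ \emph{has no boundary} if $V/\F$ has no stratum of codimension one. For $m\geq2$ this is the same as saying that $X$ has no boundary.

\begin{lemma}\label{L:slices}
Let $\F$ be a foliation of $V$.
\begin{enumerate}[(a)]
\item $\F$ has no boundary if and only if the image of each singular stratum has codimension at least two in $V/\F$. In this case the regular set is simply connected, and the slice foliations have no boundary.
\item For small $v\in H_a$, the foliation $(\F_a)_v$ is homogeneous if and only if $\F_{a+v}$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The stated condition is clearly necessary. It implies that the singular strata have codimension at least three in $V$. The regular set is then simply connected, so $\F$ is transversely orientable on it, and no holonomy group contains a reflection. Thus there is no boundary. The condition passes to slices by (F3).

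(b) By (F3), the two foliations, each multiplied by a Euclidean leaf, have diffeomorphic germs at the origin. As in \cite{Mendes}, conjugate the diffeomorphism by homotheties and pass to the limit. It follows that its differential takes leaves to leaves, so the two foliations are linearly isomorphic. Finally, a linear group that preserves each leaf preserves the norm, and so is orthogonal.
\end{proof}

\section{Complexifying the foliation}\label{S:complex}

Extend the inner product \emph{bilinearly} to $V_\C=V\otimes\C$. Gradients, transposes and orthogonal complements refer to this bilinear form, while $|\cdot|$ denotes the Hermitian norm.

Let $\cV$ be the sheaf of vector fields $\xi$ on $V_\C$ with $d\rho(\xi)=0$. It is a saturated coherent subsheaf of rank $\ell$ of the tangent sheaf. We use the same symbol in the algebraic and analytic categories, since freeness at a point means the same in both.

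The Pl\"ucker coordinates of $\ker d\rho_x$, for generic $x$, give a homogeneous polynomial map
\[ \Pi:V_\C\to\Lambda^\ell V_\C \]
whose components are real and have no common factor. Put $Z=\{\Pi=0\}$ and $V^\circ=V_\C\setminus Z$. Then $Z$ is a cone of codimension at least two, and $V^\circ$ is exactly the set over which $\cV$ is a subbundle. We denote its fiber at $x\in V^\circ$ by $T_x\subset V_\C$. The corresponding objects for $\F_a$ are written $\cV_a$ and $\Pi_a$.

The slice at $a$ describes $\cV$ not only near $a$, but also at certain complex points far from $a$.

\begin{lemma}\label{L:model}
Let $a\in V$. There are a neighborhood $U$ of $0$ in $(T_aL_a)_\C$ and a holomorphic map $\Psi:U\times(H_a)_\C\to V_\C$ with
\[ \Psi(0,v)=a+v,\qquad d\Psi_{(0,0)}=\mathrm{id},\qquad \rho(\Psi(u,v))=\rho(a+v). \]
For every $b\in H_a$, the map $\Psi$ is biholomorphic near $(0,ib)$. There it identifies $\cV$ with the direct sum of the pull-backs of the tangent sheaf of $U$ and of $\cV_a$.
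\end{lemma}
\begin{proof}
The leaf $L_a$ is a smooth submanifold and an algebraic set, so it is real analytic \cite[Proposition 8.1.8]{BCR}. Choose an analytic parametrization $y(u)$ of $L_a$ with $y(0)=a$ and $dy_0=\mathrm{id}$, and an analytic family of isometries $\phi_u:H_a\to H_{y(u)}$ with $\phi_0=\mathrm{id}$. By (F3), the polynomial maps $v\mapsto\rho(y(u)+\phi_uv)$ all lie in one orbit of $\OO(H_a)$. The orbit map has local analytic sections, so we may modify $\phi_u$ to make these maps independent of $u$. Let $\Psi$ be the holomorphic extension of $y(u)+\phi_uv$.

The differential of $\Psi$ at $(0,ib)$ is the identity on $(H_a)_\C$. On the quotient by this subspace it is $1+iB_b$, where $-B_b$ is the shape operator of $L_a$ in the direction $b$. This is invertible because $B_b$ has real eigenvalues.

The components of $v\mapsto\rho(a+v)$ are basic for $\F_a$, and this map has generic rank $m$. The kernel of its differential therefore contains $\cV_a$ and has the same rank. Since $\cV_a$ is saturated, the two are equal.
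\end{proof}

In particular, every regular $a\in V$ lies in $V^\circ$, with $T_a=(T_aL_a)_\C$.

Next we complexify the set of horizontal vectors. Let
\[ N^\circ=\{(x,z)\in V^\circ\times V_\C : z\perp T_x\},\qquad p:N^\circ\to V_\C,\quad p(x,z)=z, \]
and let $N$ be the closure of $N^\circ$ in $V_\C\times V_\C$. Thus $N^\circ$ is a vector bundle of rank $m$ over $V^\circ$, and $N$ is irreducible of dimension $n+m$. (For a representation, $N$ is a component of the zero fiber of the complex moment map; compare \cite{Sch}.)

For $(x,z)\in N^\circ$ define
\[ J_{x,z}:T_x\to V_\C,\qquad J_{x,z}u=-(d\xi_x)^Tz, \]
where $\xi$ is a local section of $\cV$ with $\xi(x)=u$. This does not depend on the choice of $\xi$ because $z\perp T_x$, and it is linear in $z$. Differentiating $\la\xi(x),x\ra=0$ gives $J_{x,x}u=u$.

For real regular $x$ and $y\in H_x$, the fields $t\mapsto J_{x,x+ty}u$ are the holonomy Jacobi fields along $x+ty$. Directly from the definition,
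\begin{equation}\label{E:J}
\la J_{x,y}u,u'\ra=\la B_yu,u'\ra,\qquad \la J_{x,y}u,w\ra=\la A_wy,u\ra
\end{equation}
for $u'\in T_x$ and $w\in H_x$, where $-B_y$ is the shape operator and $A$ is the O'Neill tensor. Since $B_y$ has real eigenvalues,
\begin{equation}\label{E:nonreal}
J_{x,\,y-\zeta x}\ \text{ is injective for all }\zeta\in\C\setminus\R.
\end{equation}

\begin{lemma}\label{L:symmetry}
In the notation above:
\begin{enumerate}[(a)]
\item $N$ is invariant under the action of $\GL_2(\C)$ on $V_\C\otimes\C^2$.
\item If $a,b\in V$ and $(a,b)\in N$, then $b\in H_a$.
\item $p$ is a submersion at $(x,z)$ if and only if $J_{x,z}$ is injective. If $z\in V^\circ$, then $J_{x,z}$ is an isomorphism from $T_x$ to $T_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The set of real pairs $(x,z)$ with $z\in H_x$ is $\GL_2(\R)$-invariant. Consider the real triples $(g,x,z)$ for which $z\in H_x$, and both $x$ and the first entry of $g\cdot(x,z)$ are regular. They are Zariski dense in $\GL_2(\C)\times N$, and the action sends them into $N^\circ$.

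(b) By Lemma \ref{L:model}, each vector in $T_aL_a$ extends to a local section $\xi$ of $\cV$. The equation $\la\xi(x),z\ra=0$ holds on $N^\circ$, and hence at $(a,b)$.

(c) The tangent space of $N^\circ$ at $(x,z)$ consists of the pairs $(\dot x,\dot z)$ with $\la u,\dot z\ra=\la J_{x,z}u,\dot x\ra$ for all $u\in T_x$. This gives the first claim, and shows that $\ker dp=(J_{x,z}T_x)^\perp$. By (a), the part of $N$ where $z\in V^\circ$ is a vector bundle over $V^\circ$ with fibers $T_z^\perp$. This gives the second claim.
\end{proof}

\begin{lemma}\label{L:degree}
Suppose that $\F$ has no boundary and $m\geq2$. Let $K\subset V_\C$ be an algebraic cone of codimension at least two.
\begin{enumerate}[(a)]
\item $p^{-1}(K)$ has codimension at least two in $N^\circ$.
\item There is a horizontal plane $P\subset V$ with $P_\C\cap K\subset\{0\}$.
\item $\Pi(z)=(\Lambda^\ell J_{x,z})\Pi(x)$ on $N^\circ$. In particular, $\Pi$ has degree $\ell$.
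\item A real point is regular if and only if it lies in $V^\circ$.
\item If $\ell>0$, then $m\geq3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma \ref{L:slices}(a), the real pairs $(x,z)$ with $x$ singular and $z\in H_x$ form a set of dimension at most $n+m-2$. Its saturation by $\operatorname{SO}(2)\subset\GL_2(\R)$ has dimension less than $n+m$. Hence there is a horizontal plane $P$ all of whose non-zero points are regular. Fix $x\in P\setminus\{0\}$. By \eqref{E:nonreal} and Lemma \ref{L:symmetry}(c), the map $J_{x,z}$ is injective for every non-zero $z\in P_\C$.

The critical set of $p$ therefore meets the fiber $T_x^\perp$ in a cone of codimension at least two. By semicontinuity the same holds for generic $x\in V^\circ$. The critical set contains no entire fiber, since $J_{x,x}$ is injective. Thus it has codimension at least two in $N^\circ$, and (a) follows.

(b) The pairs $(x,z+tx)$ with $(x,z)\in p^{-1}(K)$ and $t\in\C$ lie in a proper subvariety of $N^\circ$. Take $P$ spanned by a real pair $(x,z)\in N^\circ$ outside this subvariety, with $x$ regular and $x\notin K$.

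(c) Outside $p^{-1}(Z)$, Lemma \ref{L:symmetry}(c) shows that the two sides differ by a nowhere vanishing regular function. By (a), it extends to such a function on $N^\circ$. It is then constant on each fiber $T_x^\perp$, and it equals $1$ at $z=x$.

(d) By Lemma \ref{L:model}, a real point $a$ lies in $V^\circ$ if and only if $\Pi_a(0)\neq0$. By (c) applied to $\F_a$, this means that the leaves of $\F_a$ are points.

(e) Suppose $m=2$, and apply (b) to $K=Z$. Then $T_z=P_\C^\perp$ for all non-zero $z\in P_\C$. So $\Pi|_{P_\C}$ is a constant multivector times a binary form of degree $\ell$ with no non-trivial zeros, which forces $\ell=0$.
\end{proof}

The following is the only place where we use that $\F$ is orbit-like.

\begin{lemma}\label{L:free}
Suppose that $\F$ is orbit-like, has no boundary, and $m\geq2$. Then $\cV$ is locally free at $a+ib$ for all $a\in V\setminus\{0\}$ and $b\in H_a$.
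\end{lemma}
\begin{proof}
By Lemma \ref{L:model} it suffices to show that $\cV_a$ is free. Let $j$ be its rank. Since $\F_a$ is homogeneous, $\cV_a$ contains linear vector fields $\xi_1,\dots,\xi_j$ that are generically independent. Their wedge product is a polynomial multiple of $\Pi_a$. It is a constant multiple, because both have degree $j$ by Lemma \ref{L:degree}(c). So the $\xi_i$ form a basis of $\cV_a$ outside a set of codimension two. The coefficients of any local section in this basis extend across that set.
\end{proof}

\section{Constructing Killing fields}\label{S:Killing}

In this section and the next we assume that $\F$ has no boundary and that $\ell>0$, so $m\geq3$. The first lemma adapts the proof of Horrocks' theorem that a vector bundle on projective space splits if its restriction to a plane does \cite{Hor}, \cite[Section I.2.3]{OSS}.

\begin{lemma}\label{L:Horrocks}
Suppose there are $x\in V^\circ$ and a three-dimensional subspace $E\subset T_x^\perp$ such that $E\cap Z$ lies in finitely many lines, and $\cV$ is locally free at each non-zero point of $E$. Then $\F$ is homogeneous.
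\end{lemma}
\begin{proof}
Let $\cW\subset V_\C\otimes\cO(1)$ be the sheaf on $\PP(V_\C)$ of sections of $\cV$ that are homogeneous of degree one. It is locally free near the plane $\PP(E)$. As $u$ runs through a basis of $T_x$, the maps $z\mapsto J_{x,z}u$ form a frame of $\cW|_{\PP(E)}$ outside a finite set, by Lemma \ref{L:symmetry}(c). These sections extend across the finite set. They remain a frame, since their determinant cannot have isolated zeros. Thus $\cW|_{\PP(E)}$ is trivial.

Let $\cI$ be the ideal sheaf of $\PP(E)$. Then $\cI^k\cW/\cI^{k+1}\cW$ is a sum of copies of $\cO_{\PP^2}(-k)$, so its first cohomology vanishes. Hence each section $z\mapsto J_{x,z}u$ lifts to a compatible sequence of sections of $\cW/\cI^k\cW$, $k\geq1$.

Similarly, $\cI^k\cO(1)/\cI^{k+1}\cO(1)$ is a sum of copies of $\cO_{\PP^2}(1-k)$. Its space of sections has dimension $3$ for $k=0$, dimension $n-3$ for $k=1$, and is zero for $k\geq2$. So for $k\geq2$ the sections of $\cO(1)/\cI^k\cO(1)$ are exactly the linear forms on $V_\C$. The images of our lifts in $V_\C\otimes\cO(1)/\cI^k\cO(1)$ therefore come from a single linear vector field $\xi$. It satisfies $\xi(z)=J_{x,z}u$ for $z\in E$. The polynomial map $d\rho(\xi)$ vanishes to infinite order along $E$, so it is zero.

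Let $G$ be the identity component of the group of linear maps of $V$ that preserve $\rho$. It is a closed subgroup of $\OO(V)$, because $r^2\in\cA$. The fields just constructed belong to its complexified Lie algebra, and they span $T_z$ at any $z\in E\setminus Z$. Consequently the $G$-orbits in an open dense subset of $V$ have dimension $\ell$, and so they are leaves. By continuity and the equidistance of leaves, every $G$-invariant polynomial is basic. These polynomials separate orbits, so every leaf is an orbit.
\end{proof}

To apply this lemma we must understand the components of $p^{-1}(Z)$ of codimension exactly two. We first place $Z$ inside a small union of fibers of $\rho$.

\begin{lemma}\label{L:saturated}
There is an algebraic cone $\hat Z\supset Z$ of codimension at least two that is a union of fibers of $\rho:V_\C\to\C^d$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of elements of $\cA\otimes\C$ that vanish on $Z$, and let $\hat Z\subset V_\C$ be its zero set. Since $d\rho$ has rank less than $m$ at each point of $Z$, we have $\dim\rho(Z)<m$, so $I\neq0$.

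For $g\in\cA$, the field $\nabla g$ maps $\cA$ into itself, so it is $\rho$-related to a vector field on $\C^d$. Its local flow therefore preserves $\cV$, and hence $Z$. It follows that $\nabla g$ preserves $I$, and is tangent to each component of $\hat Z$.

Suppose that one component is a hypersurface $\{f=0\}$, with $f$ irreducible and homogeneous. Then $\la\nabla g,\nabla f\ra/f$ is a polynomial for each $g\in\cA$, and
\[ \partial g=\Av\Big(\operatorname{Re}\frac{\la\nabla g,\nabla f\ra}{f}\Big) \]
defines a derivation of $\cA$ of degree $-2$ with $\partial r^2=2\deg f>0$. Being locally nilpotent, $\partial$ generates a complete polynomial flow on the real algebraic set $R\subset\R^d$ cut out by the relations among the $\rho_i$. The flow lines are integral curves of a polynomial vector field $\eta$ on $\R^d$.

Let $R_0\subset\rho(V)\subset R$ be the image of the principal points. By (F2) it is a submanifold of dimension $m=\dim R$. The field $\eta$ is tangent to $R_0$ at those points of $R_0$ where $R$ is non-singular, and hence everywhere on $R_0$ by density. Since $\F$ has no boundary, $\rho(V)\setminus R_0$ has dimension at most $m-2$. So some flow line meets $R_0$ and avoids $\rho(V)\setminus R_0$. The set of times at which it lies in $R_0$ is open by tangency, and closed because $\rho(V)$ is closed. Thus the whole flow line lies in $\rho(V)$. But $r^2$ is a non-constant affine function of time along it, while $r^2\geq0$ on $\rho(V)$. This is a contradiction.
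\end{proof}

The next lemma finds the points at which Lemma \ref{L:free} applies. Its last step follows the idea of Kempf and Ness \cite{KN} of minimizing the Hermitian norm, with $N$ in place of the moment map.

\begin{lemma}\label{L:KN}
Let $W$ be an irreducible component of $p^{-1}(Z)$ of codimension two in $N^\circ$, and let $S$ be the closure of $p(W)$. If $\la z,z\ra$ does not vanish identically on $S$, then $S$ contains a point $a+ib$ with $a\in V\setminus\{0\}$ and $b\in H_a$.
\end{lemma}
\begin{proof}
Give $V_\C\times V_\C$ the symplectic form $\omega=\sum dx_j\wedge dz_j$.

\emph{Step 1: $W$ is coisotropic.} By Lemmas \ref{L:saturated} and \ref{L:degree}(a), $W$ is also a component of $p^{-1}(\hat Z)$. Let $w$ be a smooth point of $W$ that lies on no other component. There is a dense Zariski open set $\Omega\subset N^\circ$ on which $\rho\circ p$ is a submersion onto a smooth variety, with $d\rho$ of rank $m$ at the points of $p(\Omega)$. By Lemma \ref{L:symmetry}(a), the fibers of this submersion are open subsets of the conormal bundles of level sets of $\rho$. In particular they are Lagrangian.

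Choose a smooth algebraic curve $\Gamma$, a point $o\in\Gamma$, and a morphism $c:\Gamma\to N^\circ$ with $c(o)=w$ and $c(\Gamma\setminus\{o\})\subset\Omega$. Take the component of
\[ \{(\tau,w')\in(\Gamma\setminus\{o\})\times\Omega:\rho(p(w'))=\rho(p(c(\tau)))\} \]
that contains the graph of $c$, and let $\mathcal Y$ be its closure in $\Gamma\times N^\circ$. Then $\dim\mathcal Y=n+1$, so the fiber of $\mathcal Y$ over $o$ has an $n$-dimensional component $\Lambda$ through $w$. The map $\rho\circ p$ is constant on $\Lambda$. Hence $\Lambda\subset p^{-1}(\hat Z)$, and so $\Lambda\subset W$.

Let $t$ be a local coordinate of $\Gamma$ at $o$. Then $\omega\wedge dt=0$ on the smooth part of the normalization of $\mathcal Y$. Near a general point of a divisor lying over $\Lambda$, we can write $t=s^j$ with $s$ a coordinate function. Thus $\omega\wedge ds=0$, and $\omega$ vanishes on $\{s=0\}$. So $\Lambda$ is Lagrangian. Taking a limit of its tangent spaces, we find that $T_wW$ contains a Lagrangian subspace, and is therefore coisotropic.

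\emph{Step 2: if $f$ is a polynomial vanishing on $S$, then $(\nabla f(z),z)\in N$ for all $z\in S$.} The function $f\circ p$ vanishes on $W$, so by Step 1 its Hamiltonian field $(\nabla f(z),0)$ is tangent to $W$. Hence $(x+t\nabla f(z),z)\in N$ for all $(x,z)\in W$ and $t\in\C$. By Lemma \ref{L:symmetry}(a) we may divide the first entry by $t$. Now let $t\to\infty$, and use that $p(W)$ is dense in $S$.

\emph{Step 3: minimizing the norm.} Since $S$ is an irreducible cone, the set $S_1=\{z\in S:\la z,z\ra=1\}$ is non-empty and has pure dimension, say $s$. Its smooth points are smooth points of $S$. Let $e\in V_\C$, and let $z$ be a point of $S_1$ nearest to $e$. Then $\overline{z-e}$ is orthogonal to the tangent cone of $S_1$ at $z$, which is a complex cone of dimension $s$. So the points $e$ that have a singular nearest point form a semi-algebraic set of real dimension at most $2(s-1)+2(n-s)<2n$.

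We can therefore choose $e_k\to0$ whose nearest points $z_k$ are smooth points of $S_1$ and converge to some $z\in S_1$. Then
\[ \overline{z_k-e_k}=\nabla f_k(z_k)+\lambda_kz_k \]
for some $\lambda_k\in\C$ and some polynomials $f_k$ vanishing on $S$. Step 2 and Lemma \ref{L:symmetry}(a) give $(\overline{z_k-e_k},z_k)\in N$, and in the limit $(\bar z,z)\in N$. Write $z=a+ib$. Then $(a,b)\in N$, so $b\in H_a$ by Lemma \ref{L:symmetry}(b). Finally $a\neq0$, because $|a|^2-|b|^2=1$.
\end{proof}

\begin{proposition}\label{P:obstruction}
If $\F$ is orbit-like and inhomogeneous, then $p^{-1}(Z)$ has an irreducible component $W$ of codimension two in $N^\circ$ that dominates the base $V^\circ$, and on which $\la z,z\ra$ vanishes identically.
\end{proposition}
\begin{proof}
Suppose not. Let $Z'\subset Z$ be the algebraic cone where $\cV$ is not locally free. By Lemmas \ref{L:KN} and \ref{L:free}, $p^{-1}(Z')$ contains no codimension two component of $p^{-1}(Z)$ that dominates $V^\circ$. So for generic $x$, the cones $Z\cap T_x^\perp$ and $Z'\cap T_x^\perp$ have codimension at least two and at least three in $T_x^\perp$, respectively. A generic three-dimensional subspace of $T_x^\perp$ then satisfies the hypotheses of Lemma \ref{L:Horrocks}, a contradiction.
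\end{proof}

\section{Estimating the curvature}\label{S:curvature}

Let $D$ be the set of $x\in V^\circ$ for which the bilinear form has rank at most two on the $m$-dimensional space $T_x^\perp$. It is Zariski closed in $V^\circ$, it is invariant under scaling and conjugation, and it has no real points because $m\geq3$.

\begin{lemma}\label{L:divisor}
If $\F$ is orbit-like and inhomogeneous, then $D$ has a component of codimension one.
\end{lemma}
\begin{proof}
If $m=3$, then $D$ is the zero set in $V^\circ$ of the non-constant polynomial $\la\Pi,\Pi\ra$, and we are done. So let $m\geq4$, and suppose that $D$ has codimension at least two. Put
\[ M=\{(x,z)\in N^\circ: x\notin D,\ \la z,z\ra=0\}. \]
The fibers of $M$ over $V^\circ\setminus D$ are quadric cones of rank at least three, so they are reduced, irreducible and smooth in codimension one. In particular the hypersurface $M$ is normal. The component $W$ from Proposition \ref{P:obstruction} gives a prime divisor $W\cap M$ of $M$. By \eqref{E:nonreal} and Lemma \ref{L:degree}(c),
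\begin{equation}\label{E:avoid}
(x,x+iy)\in M\setminus W
\end{equation}
for every pair $(x,y)$ in the set
\[ \mathcal U=\{(x,y): x\in SV\text{ regular},\ y\in H_x\cap x^\perp,\ |y|=1\}. \]

We claim that $W\cap M$ is the divisor of a regular function $f$ on $M$ that is homogeneous of some degree $\delta>0$ in $z$. For generic $x$, the fiber of $W$ defines a non-zero effective divisor on a smooth projective quadric of dimension $m-2$. If $m\geq5$, every such divisor is a hypersurface section. If $m=4$, take $x$ real and generic. The points $[x+iy]$ form a totally real two-sphere in the quadric $\PP^1\times\PP^1$. Its homology class is non-zero, since its self-intersection is $-2$. It is disjoint from our divisor by \eqref{E:avoid}, and from the hyperplane section $\la x,z\ra=0$. So the class of our divisor is a multiple of the hyperplane class, and again it is a hypersurface section.

The equation of this section is found by solving linear equations, so it may be chosen with coefficients in the function field of $V^\circ$. This gives a rational function $f$ on $M$, homogeneous of degree $\delta>0$ in $z$, whose divisor is $W\cap M$ plus a combination of prime divisors that do not dominate $V^\circ$. Since the fibers of $M$ are reduced and irreducible, each of the latter is the divisor of a polynomial in $x$. Multiplying $f$ by powers of these polynomials proves the claim.

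By \eqref{E:avoid}, the formula $F(x,y)=f(x,x+iy)$ defines a continuous map $F:\mathcal U\to\C\setminus\{0\}$. The space $\mathcal U$ is simply connected, because it is an $S^{m-2}$-bundle over the regular part of $SV$. So $F$ has winding number zero along every loop.

On the other hand, Lemma \ref{L:degree}(b) provides a horizontal plane $P$ such that $P_\C$ meets $Z\cup D$ only at the origin. Its unit circle $\gamma(\theta)$ consists of regular points by Lemma \ref{L:degree}(d). Put $z=\gamma(0)+i\gamma'(0)$. Then $x\mapsto f(x,z)$ is a nowhere vanishing regular function on $P_\C\setminus\{0\}$, hence a constant $c\neq0$. Since $\gamma(\theta)+i\gamma'(\theta)=e^{-i\theta}z$, we get
\[ F(\gamma(\theta),\gamma'(\theta))=c\,e^{-i\delta\theta}. \]
This has non-zero winding number, a contradiction.
\end{proof}

Let $q$ be a reduced equation for the union of the codimension one components of $\overline D$. We may take it to be a real homogeneous polynomial.

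\begin{lemma}\label{L:positive}
The polynomial $q$ has no zeros in $V\setminus\{0\}$.
\end{lemma}
\begin{proof}
Suppose that $q(a)=0$ with $a\neq0$, and let $\Psi$ be as in Lemma \ref{L:model}. The foliation $\F_a$ is the product of the trivial foliation of $\R a$ with a foliation of $H_a\cap a^\perp$ of codimension $m-1\geq2$. By Lemma \ref{L:degree}(b), the latter has a horizontal plane $P$ such that $\Pi_a$ has no zeros on $P_\C\setminus\{0\}$. Near the origin, and wherever $\Pi_a(v)\neq0$, the map $\Psi$ takes a scale-invariant distribution $T'$ to $T$. For $w\in P_\C\setminus\{0\}$, the space $(T'_w)^\perp$ contains the real three-dimensional space $\R a\oplus P$. So the bilinear form has rank at least three on it.

Let $q_0$ be the lowest order term of $q\circ\Psi$ at the origin. Its degree $j$ is positive, so $q_0(w)=0$ for some $w\in P_\C\setminus\{0\}$. As $\epsilon\to0$, the functions $\epsilon^{-j}q(\Psi(\epsilon\,\cdot))$ converge locally uniformly to $q_0$. By Hurwitz's theorem there are $w_\epsilon\to w$ such that $q$ vanishes at $x_\epsilon=\Psi(\epsilon w_\epsilon)$. For small $\epsilon$ the point $x_\epsilon$ lies in $V^\circ$, and hence in $D$. Since $d\Psi_{(0,0)}=\mathrm{id}$, the spaces $T_{x_\epsilon}$ converge to $T'_w$. So the form has rank at most two on $(T'_w)^\perp$, a contradiction.
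\end{proof}

\begin{proposition}\label{P:curvature}
Suppose that $\F$ is orbit-like and inhomogeneous, so that $q$ is non-constant. Let $x\in SV$ be regular, and let $y,w\in H_x\cap x^\perp$ be orthonormal. Then the curvature of the corresponding plane in $X$ satisfies
\[ \sec(y,w)\geq 1+3(\im\zeta)^2 \]
for every root $\zeta$ of the polynomial $\zeta\mapsto q(y-\zeta x)$.
\end{proposition}
\begin{proof}
By Lemma \ref{L:positive}, $\zeta$ is not real. So $z=y-\zeta x$ lies in $V^\circ$, by \eqref{E:nonreal} and Lemma \ref{L:degree}(c), and therefore $z\in D$. Put
\[ v=(B_y-\zeta)^{-1}A_wy\in T_x. \]
By \eqref{E:J}, for all $u\in T_x$ we have
\[ \la J_{x,z}u,w-v\ra=\la A_wy,u\ra-\la(B_y-\zeta)u,v\ra=0. \]
Thus $T_z^\perp$ contains $w-v$. It also contains $x$ and $y$, by Lemma \ref{L:symmetry}(a). These three vectors are mutually orthogonal, $x$ and $y$ are unit vectors, and the form has rank at most two on $T_z^\perp$. Hence $w-v$ is isotropic, that is, $\la v,v\ra=-1$. Since $B_y$ is real and symmetric,
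\[ 1\leq|v|\leq\frac{|A_wy|}{|\im\zeta|}. \]
The result follows from O'Neill's formula $\sec(y,w)=1+3|A_wy|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Homogeneous foliations are orbit-like. Conversely, suppose that $\F$ is orbit-like and inhomogeneous, so in particular $\ell>0$. By Lemmas \ref{L:divisor} and \ref{L:positive}, for every orthonormal pair $x,y\in V$ the polynomial $q(y-\zeta x)$ has degree $\deg q>0$ in $\zeta$ and has no real roots. The set of such pairs is compact, so there is $\epsilon>0$ with $|\im\zeta|\geq\epsilon$ for all of these roots. Proposition \ref{P:curvature} gives $\kappa_X\geq1+3\epsilon^2>1$, contrary to the hypothesis.
\end{proof}

We now discuss the hypotheses of Theorem \ref{MT}.

\begin{remark}\label{R:exceptions}
The octonionic Hopf fibration is orbit-like and inhomogeneous, and its leaf space is a sphere of curvature $4$. Further inhomogeneous foliations arise by pulling back foliations of this sphere \cite{Rad14,GR}. We do not know whether every orbit-like inhomogeneous foliation without boundary is such a pull-back.

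The product of the Hopf foliation of $\R^{16}$ with the trivial foliation of $\R$ is inhomogeneous, has no boundary, and has $\kappa_X=1$. So the hypotheses on $X$ alone do not imply homogeneity.
\end{remark}

\begin{remark}\label{R:boundary}
We do not know whether Theorem \ref{MT} holds for leaf spaces with boundary. For irreducible isoparametric foliations it does, by \cite{Tho}. Our proof does not extend as it stands: in the presence of boundary, $p^{-1}(Z)$ can have components of codimension one along which $\cV$ is not locally free.
\end{remark}

\section{Locating inhomogeneity}\label{S:consequences}

\begin{proof}[Proof of Theorem \ref{MT:structure}]
The stratum through the origin has inhomogeneous transverse foliation, since up to a trivial factor this is $\F$ itself. Among the singular strata with this property, choose one of least codimension. By Lemma \ref{L:slices}(b), its transverse foliation is orbit-like.

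Now let $\F'$ be any orbit-like inhomogeneous transverse foliation. It has no boundary by Lemma \ref{L:slices}(a), so we may apply the previous sections to it. We let $\ell$, $m$, $\Pi$ and $q$ refer to $\F'$. Then $\dim Y=m-1\geq2$ by Lemma \ref{L:degree}(e), and (a) is Theorem \ref{MT}.

(b) Let $\sigma(\theta)=x\cos\theta+y\sin\theta$ be a horizontal geodesic projecting to $\gamma$. By Lemma \ref{L:degree}(d), it is regular at all but finitely many times in $[0,\pi]$. Fix a zero $z\neq0$ of $q$ in $\C x\oplus\C y$, and define $\zeta(\theta)$ by requiring $z$ to be a multiple of $\sigma'(\theta)-\zeta(\theta)\sigma(\theta)$. If $z$ is isotropic, then $\zeta$ is the constant $i$ or $-i$. Otherwise $z$ is a multiple of $\sigma(\theta_0)$ for some $\theta_0\in\C\setminus\R$, and $\zeta(\theta)=\cot(\theta-\theta_0)$. In both cases the mean of $\im\zeta$ over $[0,\pi]$ is $\pm1$, so the mean of $(\im\zeta)^2$ is at least $1$. Now apply Proposition \ref{P:curvature}.

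(c) Near a point of $V^\circ$, the polynomial $\la\Pi,\Pi\ra$ is a unit times the determinant of the Gram matrix of a frame of $T$. At a point $x\in D$ this matrix has corank $\dim(T_x\cap T_x^\perp)\geq m-2$. Therefore $q^{m-2}$ divides $\la\Pi,\Pi\ra$. By Lemmas \ref{L:degree}(c) and \ref{L:positive},
\[ 2\ell\geq(m-2)\deg q\geq2(m-2). \]
Suppose that $\ell<\dim Y=m-1$. Then equality holds throughout, so $\la\Pi,\Pi\ra$ is a constant multiple of $q^{m-2}$ and has no real zeros other than the origin. By Lemma \ref{L:degree}(d), $\F'$ has no singular leaves in the sphere. By \cite[Corollary 1.2]{LW}, a Riemannian foliation of a round sphere without singular leaves is either homogeneous or the octonionic Hopf fibration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:codim}]
The regular leaves of the transverse foliation of $\Sigma$ have dimension $\ell'=\ell-\ell_\Sigma\geq1$. Its leaf space $Y$ has dimension
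\[ \dim Y=\codim\Sigma-1-\ell'\geq\ell'+1. \]
The image of $\Sigma$ in $V/\F$ has codimension $\dim Y+1\geq3$, so $\F$ has no boundary by Lemma \ref{L:slices}(a). If $\F$ is inhomogeneous, Theorem \ref{MT:structure}(c) shows that some transverse foliation is the octonionic Hopf fibration. For that stratum, $\codim\Sigma=16=2\ell'+2$. Conversely, the transverse foliations of a homogeneous foliation are homogeneous, and the octonionic Hopf fibration is not.
\end{proof}

\begin{remark}
Whenever Theorem \ref{MT} or \ref{MT:codim} yields homogeneity, the results on orbit spaces become available for $\F$. In particular, by \cite{Mendes}, every element of $\Isom(V/\F)_0$ is then induced by an isometry of $V$ that permutes the leaves, and the simple factors of $\Isom(X)_0$ are of classical type.
\end{remark}

\end{document}
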